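# A boundary element method with $O(\log^4k)$ degrees of freedom for scattering by three-dimensional screens and convex polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study scattering of a plane wave of wavenumber $k$ by a sound-soft planar polygonal screen or convex polyhedron in three dimensions. We prove that, up to any prescribed power of $1/k$, the boundary density is a finite sum of terms $e^{ik\psi}v$. The phases $\psi$ are semialgebraic and independent of $k$, and the amplitudes $v$ are analytic and non-oscillatory on a fixed family of curved cells. This yields a hybrid numerical-asymptotic $hp$ Galerkin method which, for every $M$, has error $O(k^{-M})$ with $O(\log^4k)$ degrees of freedom, uniformly in the incident direction. Conventional boundary element methods use at least of order $k^2$ degrees of freedom.

**Keywords:** high frequency scattering; hybrid numerical-asymptotic method; screen; polyhedron; vertex diffraction; semialgebraic geometry.

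## 1 Introduction

A flat polygonal plate and a convex polyhedron are the basic three-dimensional scatterers whose edges and vertices diffract a wave repeatedly. Hybrid numerical-asymptotic (HNA) boundary element methods aim to solve such problems with a number of unknowns almost independent of the frequency, by building the oscillation into the basis functions. For collinear screens in two dimensions, Hewett, Langdon and Chandler-Wilde [17] proved that $O(\log^2k)$ unknowns maintain any accuracy. Three-dimensional versions have been tested numerically [5, §7.6], [15], but we know of no published polylogarithmic bound for a scatterer with vertices. We prove such a bound here.

The incident wave is $u^i(x)=e^{ikx\cdot d}$, with $k>0$ and $d\in\mathbb S^2$. The scatterer $\Omega\subset\mathbb R^3$ is of one of two kinds.

* **(S)** $\Omega=\overline\Gamma$, where $\Gamma$ is a bounded Lipschitz open subset of the plane $x_3=0$ whose boundary consists of finitely many segments. It need not be convex, connected or simply connected.
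* **(C)** $\Omega$ is a convex polyhedron with the origin in its interior, and $\Gamma=\partial\Omega$.

Put $D=\mathbb R^3\setminus\Omega$. Faces are closed, and each component of a screen counts as two faces, one for each side. For a face $F$, let $n_F$ be the unit normal pointing into $D$, and let $\ell_F$ be the affine function with gradient $n_F$ that vanishes on $F$. In both cases
$$\ell_F\le0\ \text{ on }\Omega\quad\text{for every face }F.\tag{1.1}$$

**Definition 1.1 (Problem P).** Find $u$, of locally finite energy in $D$, such that $\Delta u+k^2u=0$ in $D$, $u=0$ on $\Gamma$, and $u-u^i$ satisfies the Sommerfeld radiation condition.

Write $[\partial_nu]$ for the normal derivative in case (C), and for the sum of the normal derivatives on the two sides in case (S). The boundary unknown is $\phi=[\partial_nu]$. It lies in $\mathcal H$, where $\mathcal H=\tilde H^{-1/2}(\Gamma)$ in case (S) and $\mathcal H=L^2(\Gamma)$ in case (C).

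**Theorem 1.2.** *For every $M>0$ there is a constant $C$, depending only on $\Omega$ and $M$, with the following property. For all $k\ge2$ and $d\in\mathbb S^2$ there is an HNA space $V_{N,k}$, of the form (7.1), such that*
$$N=\dim V_{N,k}\le C\log^4k,\qquad \|\phi-\phi_N\|_{\mathcal H}\le Ck^{-M},$$
*where $\phi_N$ is the Galerkin solution. The same error bound holds for the far field pattern, and for $u$ at all points at distance at least $1/k$ from $\Omega$.*

The space is spanned by products $e^{ik\psi}P_1(s_1)P_2(s_2)$. Here $(s_1,s_2)$ are coordinates on a curved cell, and $P_1,P_2$ are piecewise polynomials on geometric meshes. The phases and cells come from a finite list that is independent of $k$. The theorem counts degrees of freedom: we do not estimate $C$, analyse quadrature or report computations.

The obstacle in three dimensions is to control the amplitudes across all the intersecting shadow boundaries of multiply diffracted waves. We do not compute these transition fields. Instead we find a class of functions, called tame, which the wave equation preserves and whose Fourier transforms in time have exactly the HNA form.

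The class is introduced in §2 and the integral equations in §3. The decomposition of $\phi$ is stated in §4 and reduced there to two propositions. These are the tameness of the transient field, proved in §5, and a resonance-free region, proved in §6. The approximation space is constructed in §7 and the Galerkin method is analysed in §8.

We close this section with related work. Rigorous logarithmic bounds are known in two dimensions for convex polygons [7, 18], for screens [17] and for a class of nonconvex polygons [6]. Mesh grading towards shadow boundaries was studied by Hewett [16]. In three dimensions, Ganesh and Hawkins [13] treat smooth convex obstacles. The recent phase-space method of [8] needs about $k^{5/2}$ volume unknowns.

Several of our tools have antecedents. Lemma 2.2 is an elementary variant of the Lion–Rolin preparation theorem [19] and of the complex cells of Binyamini and Novikov [2]. Stability under integration was proved for smaller classes of explicit functions by Cluckers and co-authors [10, 11]. The wedge formulae in §5 go back to Sommerfeld and Macdonald, and the cone formula is due to Cheeger and Taylor [9]. Baskin and Wunsch [1] proved a logarithmic resonance-free region for nontrapping polygons. Our argument in §6 is different, but it rests on the same principle, due to Melrose and Wunsch [20]: a wave that does not focus is weakened by diffraction.

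## 2 Function spaces

Sobolev spaces are as in [17, §2], with norms independent of $k$. Put $q_0=4/3$ in case (S) and $q_0=2$ in case (C). Then $L^{q_0}(\Gamma)\subset\mathcal H$ continuously, by the Sobolev embedding.

We use elementary facts on semialgebraic sets and functions freely [3]. A *tube* is a set $\{w\in\mathbb C^m:|\operatorname{Im}w_i|<\eta\text{ for all }i\}$ with $\eta>0$. Let $\mathcal A_m$ be the space of functions $G$ that are holomorphic on some tube and satisfy $|G(w)|\le Ce^{A|w|}$ there for some $C,A$.

**Definition 2.1.** A function $f$ on a bounded semialgebraic subset of $\mathbb R^n$ is *tame* if its domain is covered, up to a null set, by finitely many semialgebraic sets on each of which
$$f=G(\log g_1,\dots,\log g_m)\quad\text{a.e.},$$
with $G\in\mathcal A_m$ and $g_1,\dots,g_m$ positive and semialgebraic.

Semialgebraic functions are tame, and so are sums and products of tame functions. Tameness is preserved by semialgebraic substitutions under which null sets have null preimages. It is also preserved by freezing some variables at almost any value.

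Points of $\mathbb S^2$ or $\Gamma$ are described by finitely many graph charts. An *angle* $\theta$ ranges over a bounded interval and is described by $\tan(\theta/m)$ for a large integer $m$. Thus $\cos\theta$, $\sin\theta$ and sums of angles are semialgebraic. An *exponential variable* $\sigma>0$ is described by $e^{-\sigma}$. Lebesgue spaces refer to these coordinates.

We shall use the following criterion.

**(T)** *Let $G$ be holomorphic and bounded on a complex neighbourhood, of fixed width, of a product of closed real intervals. Let each $y_i$ take values in the $i$th interval, and be an angle or the logarithm of a positive semialgebraic function. Then $G(y_1,\dots,y_m)$ is tame.*

Indeed, an angle is an analytic function of such a logarithm on a compact interval. If the interval for $\log g$ is not $\mathbb R$, we may assume, replacing $g$ by $1/g$ if necessary, that $a\le g\le b$ with $0\le a<b<\infty$. Where $g$ equals an endpoint we drop the variable. Elsewhere we substitute $g=(a+be^w)/(1+e^w)$ with $w=\log((g-a)/(b-g))$. The map $w\mapsto\log g$ has bounded derivative on a strip, so the composite is bounded and holomorphic on a tube.

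A *cell* is a set
$$E=\{x:a_i(x_1,\dots,x_{i-1})<x_i<b_i(x_1,\dots,x_{i-1}),\ 1\le i\le n\}$$
with bounded continuous semialgebraic *walls* $a_i<b_i$. It carries the coordinates
$$s_i=\frac{x_i-a_i}{b_i-a_i}\in(0,1),\qquad z_i=\frac{s_i}{1-s_i},\qquad w_i=\log z_i\in\mathbb R.$$
A *decomposition* of the box $(-L,L)^n$ is obtained from one of $(-L,L)^{n-1}$ by cutting the cylinder over each cell along finitely many walls. Its cells are disjoint and cover the box up to a null set. A real semialgebraic function is *regular* on $E$ if it vanishes identically, or if it extends, as a function of $z$, to a zero-free holomorphic semialgebraic function on some polysector $\{|\arg z_i|<\eta\text{ for all }i\}$.

**Lemma 2.2.** *(i) If $g\not\equiv0$ is regular, then $\log|g|$ extends holomorphically in $w$ to a tube, with bounded gradient.*

*(ii) Given finitely many real semialgebraic functions on a box, there is a decomposition on each cell of which these functions, the walls and the widths $b_i-a_i$ are regular.*

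*Proof.* (i) The polysector is a finite union of connected sets on each of which $\operatorname{Re}g$ and $\operatorname{Im}g$ have constant sign. So a continuous branch of $\arg g$ is bounded. The Borel–Carathéodory inequality then bounds the gradient of $\log g$ on a thinner tube.

(ii) We use induction on $n$, the case $n=0$ being trivial. Off an algebraic hypersurface, each given $g$ is continuous and satisfies $g\,P_g(x,g)=0$, where $P_g(x,T)$ is a squarefree polynomial with $P_g(x,0)\not\equiv0$. Choose a nonzero real polynomial $Q(x)$ that vanishes on these hypersurfaces and is divisible by $L^2-x_n^2$ and by the leading coefficients, constant terms and discriminants of all the $P_g$. Write
$$Q(x)=c(x')\prod_j\bigl(x_n-\alpha_j(x')-i\beta_j(x')\bigr),\qquad x=(x',x_n),$$
where $c(x')\neq0$, with the roots ordered lexicographically. The $\alpha_j,\beta_j$ are semialgebraic. Apply the induction hypothesis to $c$, $\alpha_j$, $\beta_j$ and $\alpha_j-\alpha_l$, and cut along the distinct $\alpha_j$ in $[-L,L]$.

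Consider a resulting cell with last walls $a<b$. The map $z\mapsto x$ and the factorisation of $Q$ extend holomorphically to a polysector. If $\alpha_j\le a$, then
$$x_n-\alpha_j-i\beta_j=(a-\alpha_j)+(b-a)\frac{z_n}{1+z_n}-i\beta_j.$$
By (i), on a thin polysector the first two terms have a nonzero sum with argument in $(-\pi/8,\pi/8)$. The last term is zero or within $\pi/8$ of the imaginary axis. So this factor does not vanish. The case $\alpha_j\ge b$ is symmetric, and hence $Q\neq0$ on the polysector.

On the cell, $g$ is either identically zero or a simple nonzero root of $P_g$. Such a root continues holomorphically, without zeros, to the simply connected polysector. Its graph is a connected component of a semialgebraic set, so it is semialgebraic. ∎

**Lemma 2.3.** *Let $f$ be tame on a box in $\mathbb R^n$.*

*(i) There is a decomposition on each cell of which $f=G(w)$ a.e., with $G\in\mathcal A_n$.*

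*(ii) A distributional derivative of $f$ is tame on any open semialgebraic set on which it is locally integrable.*

*(iii) If $f\in L^p$ for some $p>1$, then $\int f\,dx_n$ is tame.*

*(iv) If $f\in L^p$ for some $p>1$, there is a decomposition of the $x'$-box on each cell of which*
$$\int e^{ikx_n}f\,dx_n=\sum_{j=1}^Je^{ik\psi_j(x')}G_j(k;w'),\qquad k\ge0.$$
*Here the $\psi_j$ are continuous and semialgebraic, and the $G_j(k;\cdot)$ are holomorphic on a tube and bounded there by $Ce^{A|w'|}$. The cells, the $\psi_j$, the tube, $C$ and $A$ are independent of $k$.*

*Proof.* For (i), apply Lemma 2.2 to the $g_i$ and to the indicator functions of the sets in Definition 2.1. Part (ii) follows by the chain rule, since $\partial_jw_i=\partial_jz_i/z_i$ is semialgebraic.

Suppose $f\in L^p$. We claim that on a thinner tube
$$|G(w)|\le Ce^{A|w'|+\gamma|w_n|}\quad\text{with }\gamma<1.\tag{2.1}$$
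By Lemma 2.2(i), the Jacobian $dx/dw=\prod(b_i-a_i)s_i(1-s_i)$ is at least $ce^{-A|w'|-|w_n|}$. So the $L^1$ norm of $G$ on the unit cube about a real point $w$ is at most $m=Ce^{A|w'|+|w_n|/p}$. On a polydisc of fixed radius $\eta$ about $w$ we have $|G|\le K=Ce^{A|w|}$, and we may assume $m\le K$.

On the polydisc of radius $\eta'\le\eta/2$, the Taylor polynomial of degree less than $l$ differs from $G$ by at most $2K(\eta'/\eta)^l$. The supremum of this polynomial is at most $C_{\eta'}C_n^l$ times its $L^1$ norm on the real part of that polydisc, for a dimensional constant $C_n\ge2$. Hence
$$|G|\le CC_n^l\bigl(m+K(\eta'/\eta)^l\bigr)$$
there. Given $0<\epsilon<1$, take $\eta'=\eta C_n^{-1/\epsilon}$ and the least $l$ with $(\eta'/\eta)^l\le m/K$. Then $|G|\le Cm^{1-\epsilon}K^\epsilon$, which gives (2.1) for small $\epsilon$.

A cell with last walls $a,b$ contributes to the integral in (iv) the term
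$$(b-a)\int_0^1e^{ik(a+(b-a)s)}\,G\Bigl(w',\log\frac s{1-s}\Bigr)ds.$$
With $k=0$, (2.1) proves (iii).

In general, deform the path into the broken line from $0$ through $\frac12+i\epsilon$ to $1$, with $\epsilon$ small. Extract the factor $e^{ika}$ on the first segment and $e^{ikb}$ on the second. The remaining exponentials are $e^{ik(b-a)s}$ and $e^{ik(b-a)(s-1)}$. They have modulus at most one when $w'$ lies in a tube so thin that $|\arg(b-a)|<\epsilon$. Now (2.1) gives (iv), with the walls as phases. ∎

## 3 Integral equation formulation

Let $\Phi_k(x)=e^{ik|x|}/(4\pi|x|)$. The solution of Problem P is
$$u(x)=u^i(x)-\int_\Gamma\Phi_k(x-y)\phi(y)\,ds(y).\tag{3.1}$$
Let $S_k$ and $D_k'$ be the single-layer and adjoint double-layer operators. The density satisfies $A_k\phi=f_k$, where in case (S)
$$A_k=S_k,\qquad f_k=u^i|_\Gamma.$$
In case (C) we use the star-combined formulation of [21]:
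$$A_k=(x\cdot n)(\tfrac12I+D_k')+x\cdot\nabla_\Gamma S_k+(1-ik|x|)S_k,\qquad f_k=x\cdot\nabla u^i+(1-ik|x|)u^i.$$

In case (S), $A_k$ has coercivity constant at least $1/(2\sqrt2)$ and norm $O(k^{1/2})$, in the wavenumber-dependent $\tilde H^{-1/2}$ norm [4]. In case (C), it has coercivity constant at least $\frac12\operatorname{ess\,inf}(x\cdot n)>0$ in $L^2(\Gamma)$ [21]. Comparison of kernels with $k=0$ shows that its norm is $O(k^2)$. Céa's lemma therefore gives the following.

**Lemma 3.1.** *For $k\ge2$ and every finite-dimensional $V\subset\mathcal H$, the Galerkin solution $\phi_V\in V$ of $A_k\phi=f_k$ exists, is unique, and satisfies*
$$\|\phi-\phi_V\|_{\mathcal H}\le Ck^2\inf_{v\in V}\|\phi-v\|_{\mathcal H}.$$

We also need slightly more integrability than $L^{q_0}$. Put $\Omega_\rho=\{x\in D:\operatorname{dist}(x,\Omega)<\rho\}$, and let $d_e$ and $d_v$ be the distances to the edges and to the vertices.

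**Lemma 3.2.** *There is $q>q_0$ with the following property. If $v$ has finite energy in $\Omega_2$, vanishes on $\Gamma$, and solves $\Delta v+z^2v=0$ with $z\in\mathbb C$, $|z|\ge1$, then*
$$\|[\partial_nv]\|_{L^q(\Gamma)}\le C|z|^4\|v\|_{L^2(\Omega_2)}.$$

*Proof.* By local boundedness [14, Ch. 8], $|v|+|\Delta v|\le C|z|^4\|v\|_{L^2(\Omega_2)}$ on $\Omega_1$. Normalise this bound to $1$. Then $|v|\le Cd_v^\epsilon$ near $\Omega$, with $\epsilon=0$ in case (S). In case (C) it holds with some $\epsilon>0$, by boundary Hölder regularity [14, Ch. 8].

Let $\beta$ be the exterior angle at an edge, and let $0<\gamma<\gamma'<\pi/\beta$. In cylindrical coordinates about the edge, the function $\varrho^\gamma\cos(\gamma'(\theta-\beta/2))$ is at least $c\varrho^\gamma$, and its Laplacian is at most $-c\varrho^{\gamma-2}$. Add a small multiple of the square of the axial coordinate, and use the result as a barrier on rescaled balls of radius $cd_v$ centred on the edge. This gives $|v|\le Cd_v^\epsilon(d_e/d_v)^\gamma$.

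Odd reflection and the interior gradient estimate now give $|\partial_nv|\le Cd_e^{\gamma-1}d_v^{\epsilon-\gamma}$. This function is in $L^q(\Gamma)$ if $(1-\gamma)q<1$ and $(1-\epsilon)q<2$. In case (S) take $\gamma=2/5$ and $q=3/2$. In case (C) take $\gamma>1/2$ and $q$ slightly larger than $2$. ∎

## 4 Analyticity and regularity of solutions

We regard $\phi$ as a function of the four variables $(d,x)\in\mathbb S^2\times\Gamma$, in that order.

**Theorem 4.1.** *For every $M>0$ there are a decomposition of $\mathbb S^2\times\Gamma$ into cells $E$, chart by chart, and continuous semialgebraic phases $\psi_{E,1},\dots,\psi_{E,J}$ on each cell, all independent of $k$, such that the following holds. For $k\ge2$, and for every $d$ that lies in a base cell for each chart of $\Gamma$,*
$$\Bigl\|\phi-\sum_E\mathbf 1_E\sum_{j=1}^Je^{ik\psi_{E,j}}\,v_{E,j}(k;w)\Bigr\|_{L^q(\Gamma)}\le Ck^{-M}.\tag{4.1}$$
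*The amplitudes are holomorphic on a tube in $\mathbb C^4$ and satisfy $|v_{E,j}(k;w)|\le Ck^7e^{A|w|}$ there. The tube, $C$ and $A$ are independent of $k$ and $d$.*

**Remark 4.2.** This is the analogue of [17, Theorem 4.1]. The amplitudes do not oscillate, since the width of the tube is independent of $k$. They may be singular at the walls of the cells, which play the role of edges and shadow boundaries.

The proof uses two propositions. Let $P$ be the positive Dirichlet Laplacian in $D$, and let $B=B(0,L)$ be a ball containing $\Omega\cup\Omega_4$. The resolvent $\mathcal R(z)=(P-z^2)^{-1}$, acting on functions supported in $B$, continues meromorphically from $\operatorname{Im}z>0$ to $\mathbb C$ and has no positive real poles [12, Ch. 4].

Fix $\chi\in C_0^\infty(B)$ equal to $1$ on $\Omega\cup\Omega_2$. The total field at wavenumber $z$ is
$$u(z)=(1-\chi)e^{izx\cdot d}-\mathcal R(z)[\Delta,\chi]e^{izx\cdot d},\tag{4.2}$$
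and we write $\phi(z)=[\partial_nu(z)]$. On the line $\operatorname{Im}z=1$ the spectral theorem gives $\|u(z)\|_{L^2(B)}\le C$. So $\|\phi(z)\|_{L^q}\le C|z|^4$ on that line.

Let $U$ be the solution of the Dirichlet wave equation in $D$ that equals $(t-x\cdot d)_+^6/6!$ for $t\le-L$. Its transform $\int e^{izt}U\,dt$ is $(-iz)^{-7}u(z)$. Hence $U$, $\nabla U$ and $\Delta U$ are continuous in $t$ with values in $L^2_{\rm loc}$, and
$$\Psi(t):=[\partial_nU(t)]=\frac1{2\pi}\int_{\operatorname{Im}z=1}e^{-izt}(-iz)^{-7}\phi(z)\,dz\tag{4.3}$$
is continuous with values in $L^q(\Gamma)$. The bounds are uniform in $d$.

**Proposition 4.3.** *For every $T$, the function $\Psi$ is tame on $\mathbb S^2\times\Gamma\times(-T,T)$.*

**Proposition 4.4.** *There are $\delta,\lambda_0,A>0$ such that $\mathcal R(k)$ has no poles in the region $\operatorname{Re}k\ge\lambda_0$, $-\delta\log\operatorname{Re}k\le\operatorname{Im}k\le1$, and satisfies $\|\mathcal R(k)\|_{L^2(B)\to L^2(B)}\le|k|^A$ there.*

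By (4.2) and Lemma 3.2, $\|\phi(z)\|_{L^q}$ is polynomially bounded in this region. Differentiating (4.2) in $d$, we also obtain, after increasing $A$,
$$\|\phi(k,d)\|_{L^q}\le Ck^A,\qquad\|\phi(k,d)-\phi(k,d')\|_{L^q}\le Ck^A|d-d'|\qquad(k\ge2).\tag{4.4}$$

*Proof of Theorem 4.1.* Let $\chi_T$ be a piecewise polynomial of class $C^m$ that equals $1$ for $t\le T$ and $0$ for $t\ge T+1$. By (4.3),
$$\int e^{ikt}\chi_T\Psi\,dt=\frac1{2\pi}\int_{\operatorname{Im}z=1}(-iz)^{-7}\phi(z)\,\Xi(k-z)\,dz,\qquad \Xi(\zeta)=\frac i\zeta\int e^{i\zeta t}\chi_T'(t)\,dt.$$
For large $k$, push the part $|\operatorname{Re}z-k|\le k/2$ of the contour down to $\operatorname{Im}z=-\delta\log(k/2)$. The pole at $z=k$ contributes $(-ik)^{-7}\phi(k)$. On the new horizontal segment $|\Xi|\le Ck^{-\delta T}$, and on the rest of the contour $|\Xi|\le Ck^{-m}$.

Take $T$ and $m$ large in terms of $M$. Then
$$\Bigl\|\phi(k)-(-ik)^7\int e^{ikt}\chi_T\Psi\,dt\Bigr\|_{L^q(\Gamma)}\le Ck^{-M}.$$
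For bounded $k\ge2$ this inequality is immediate.

The function $\chi_T\Psi$ has bounded support, lies in $L^q$, and is tame by Proposition 4.3. So Lemma 2.3(iv) gives (4.1) for almost every $d$. By (4.4) and Fatou's lemma, it holds for all $d$ in the base cells. ∎

The next two sections prove the propositions. They are not needed to follow the construction of the method in §7.

## 5 The transient field

We first treat the wave equation on the spherical cross-section of a cone, then on the cone, and then in $D$.

For $\varrho,s>0$ and $c\le1$, put $\mathsf R(c)=(\varrho^2+s^2-2\varrho sc)^{1/2}$. For $\nu\ge0$, $\operatorname{Re}p>0$ and $\varrho<s$,
$$I_\nu(p\varrho)K_\nu(ps)=\frac1\pi\int_0^\pi K_0\bigl(p\mathsf R(\cos\varphi)\bigr)\cos\nu\varphi\,d\varphi-\frac{\sin\pi\nu}\pi\int_0^\infty K_0\bigl(p\mathsf R(-\cosh\xi)\bigr)e^{-\nu\xi}d\xi.\tag{5.1}$$
This classical identity follows by inserting Schläfli's integral for $I_\nu$ into
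$$I_\nu(p\varrho)K_\nu(ps)=\int_0^\infty e^{-p^2t-(\varrho^2+s^2)/4t}I_\nu(\varrho s/2t)\,\frac{dt}{2t};$$
see [22].

Consider the planar wedge $0<\theta<\beta$ with $\pi\le\beta\le2\pi$. Define
$$Z(\zeta)=\sum_{m\ge1}e^{im\pi\zeta/\beta},\qquad \mathsf J(\varphi,\xi)=-\frac1\beta\sum_\pm\operatorname{Im}Z(\pi\pm\varphi+i\xi),$$
and, for a function $g$ on $(-\infty,1]$,
$$\mathsf M[g](\varphi)=\sum_{j:\,|\varphi-2j\beta|<\pi}g\bigl(\cos(\varphi-2j\beta)\bigr)+\int_0^\infty\mathsf J(\varphi,\xi)\,g(-\cosh\xi)\,d\xi.$$
Sum (5.1) over the angular modes $\nu=m\pi/\beta$. This shows that the Dirichlet Green's function of $-\Delta+p^2$ between $(\varrho,\theta)$ and $(s,\theta')$ is
$$\mathsf M[g](\theta-\theta')-\mathsf M[g](\theta+\theta'),\qquad g(c)=\frac1{2\pi}K_0\bigl(p\mathsf R(c)\bigr).\tag{5.2}$$

We treat $\xi$ as an exponential variable. Near a pole $\zeta_0\in2\beta\mathbb Z$, the function $Z(\zeta)$ differs from $(\beta/\pi)(e^{-i(\zeta-\zeta_0)}-1)^{-1}$ by a holomorphic function. The latter expression is semialgebraic in our coordinates, so $\mathsf J$ is tame by (T). Since the poles are simple and $\mathsf J=O(e^{-\xi/2})$ at infinity,
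$$e^\xi\mathsf J\in L^{3/2}\bigl(d\varphi\,d(e^{-\xi})\bigr).\tag{5.3}$$

Near each point of $\overline D$, the domain coincides with a cone $\mathcal C$ over an open set $Y\subset\mathbb S^2$. Let $\Delta_Y$ be the Dirichlet Laplacian on $Y$. Put $\nu=(\frac14-\Delta_Y)^{1/2}$, and
$$\Sigma(t)=\nu^{-1}\sin t\nu,\qquad \mathsf E(\sigma)=\nu^{-1}e^{-\sigma\nu}.$$
The Green's function of the Laplacian in $\mathcal C$ is
$$\tfrac12(|x||y|)^{-1/2}\,\mathsf E\bigl(\bigl|\log(|x|/|y|)\bigr|;\hat x,\hat y\bigr).$$
Comparison with $\mathbb R^3$ gives, for $\sigma>0$,
$$0\le\mathsf E(\sigma;\omega,\omega')\le\frac1{2\pi}(2\cosh\sigma-2\,\omega\cdot\omega')^{-1/2}.\tag{5.4}$$

**Lemma 5.1.** *Let $g(\omega,y)$ be tame and square integrable, where $\omega\in Y$ and $y$ is a parameter. Then $\cos(t\nu)g$, $\Sigma(\pi)g$ and $\mathsf E(\sigma)g$ are tame. Here $t$ is treated as an angle and $\sigma$ as an exponential variable.*

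*Proof.* Near each $\omega_0\in\overline Y$, the set $Y$ coincides with a *model*. This is the whole sphere, a lune $0<\theta<\beta$ with pole $\omega_0$, or a pair of complementary hemispheres, which we treat separately.

*Step 1: the models.* Use polar coordinates $(\vartheta,\theta)$, and put
$$m(c)=\cos\vartheta\cos\vartheta'+c\sin\vartheta\sin\vartheta'\le1.$$
The cone over a lune is a wedge. Put $p=|\zeta|$ in (5.2), where $\zeta$ is the Fourier variable along its edge, and invert the transform. This shows that the kernel of $\mathsf E(\sigma)$ is the expression (5.2) with
$$g(c)=\frac1{2\pi}\bigl(2\cosh\sigma-2m(c)\bigr)^{-1/2}.$$
On the sphere there is just one term, with $c=\cos(\theta-\theta')$. The function $(1-e^{-\sigma})g$ is bounded. So the model kernel of $\mathsf E$ is tame, by (5.3) and Lemma 2.3(iii).

Let $\sigma\to-it$ from the right half-plane, with $0<t<1$, and take imaginary parts. We find that the kernel of $\Sigma(t)$ is (5.2) with
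$$g(c)=\frac1{2\pi}\bigl(2m(c)-2\cos t\bigr)_+^{-1/2}.$$
Both before and after the limit, $tg$ is bounded in $L^{3/2}(0,1)$ as a function of $t$, uniformly in the other variables. This justifies the limit. Together with (5.3), it also shows that the integrands defining $t\,\Sigma(t)$ applied to our datum are in $L^{3/2}$ jointly in all variables. By Lemma 2.3(iii), $\Sigma(t)$ preserves tameness on the models.

*Step 2: waves on $Y$.* By finite speed of propagation and compactness, there is $t_*>0$, depending only on $Y$, such that $\Sigma(t)g$ is tame for $|t|<t_*$. Differentiation shows the same for $\cos(t\nu)g$.

Suppose that $\cos(t\nu)g$ is tame for $|t|<T$, where $T\ge t_*$. Regard $t$ as a further parameter. Then
$$\cos((t+\tau)\nu)g=2\cos(\tau\nu)\cos(t\nu)g-\cos((t-\tau)\nu)g$$
is tame for $0<t<T$ and $0<\tau<t_*$. Freezing a suitable $\tau>t_*/2$ extends the range to $|t|<T+t_*/2$. So $\cos(t\nu)g$ is tame on every bounded time interval. Hence $\Sigma(\pi)g=\int_0^\pi\cos(t\nu)g\,dt$ is tame.

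*Step 3: the kernel of $\mathsf E$.* Fix $\omega_0,\omega_0'\in\overline Y$ and small discs $O,O'$ about them. On $O\times O'$, let $H(\sigma)$ be the kernel of $\mathsf E(\sigma)$, minus the model kernel if $\omega_0=\omega_0'$.

By the eigenfunction expansion, the Cauchy–Schwarz inequality and (5.4), $H$ is holomorphic for $\operatorname{Re}\sigma>0$ and satisfies $|H|\le C/\operatorname{Re}\sigma$. It is continuous in $(\omega,\omega')$ and satisfies the Dirichlet condition in each variable.

Now $\mathsf E(it)-\mathsf E(-it)=-2i\Sigma(t)$. So finite speed of propagation gives $H(it)=H(-it)$, as operators $L^2(O')\to L^2(O)$, for $|t|<2t_0$ and some $t_0>0$. Thus $H$ extends as an even holomorphic operator function to the disc $|\sigma|<2t_0$.

On the circle $|\sigma|=t_0$ we have $|\sigma^2+t_0^2|=2t_0|\operatorname{Re}\sigma|$, so the kernel $(\sigma^2+t_0^2)H(\sigma)$ is uniformly bounded there. Apply Cauchy's formula to it. We conclude that, for $\sigma$ in a neighbourhood of fixed width of $[0,\infty)$, the kernel $H$ is bounded, continuous and holomorphic in $\sigma$, and satisfies the Dirichlet conditions.

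For $\sigma$ in a smaller such neighbourhood and $|x|,|y|$ near $1$, the bounded function
$$(|x||y|)^{-1/2}H\bigl(\sigma+\log(|x|/|y|);\hat x,\hat y\bigr)$$
is harmonic in $x$ and in $y$. Use polar coordinates $(\vartheta,\theta)$ about $\omega_0$ and $(\vartheta',\theta')$ about $\omega_0'$, and restrict to the discs of half the radius. After odd reflection, the function is separately harmonic on a product of balls of radii $c\vartheta$ and $c\vartheta'$ about any given pair of points. The product of the two Poisson integrals extends it holomorphically, with a uniform bound, to complex balls of comparable radii.

Hence $H$ satisfies (T) in the variables $\sigma$, $\log\tan(\vartheta/2)$, $\theta$, $\log\tan(\vartheta'/2)$, $\theta'$. By Step 1 and compactness, the kernel of $\mathsf E$ is tame. By (5.4) its product with $g(\omega',y)$ is in $L^{3/2}$, and Lemma 2.3(iii) applies. ∎

**Lemma 5.2.** *Let $P_{\mathcal C}$ be the positive Dirichlet Laplacian on $\mathcal C$. If $g(x,y)$ is tame, square integrable and of bounded support, then $\cos(\tau\sqrt{P_{\mathcal C}})g$ is tame for $0<\tau<1$.*

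*Proof.* Put $g_s(\omega)=s\,g(s\omega,y)$, which is tame and in $L^2(ds\,d\omega\,dy)$. The kernel of $(P_{\mathcal C}+p^2)^{-1}$ is $(\varrho s)^{-1/2}I_\nu(p\min(\varrho,s))K_\nu(p\max(\varrho,s))$. Also, $K_0(pR)$ is the Laplace transform of $(\tau^2-R^2)_+^{-1/2}$.

By (5.1), the value of $P_{\mathcal C}^{-1/2}\sin(\tau\sqrt{P_{\mathcal C}})g$ at radius $\varrho$ is therefore
$$\frac1{\pi\sqrt\varrho}\int_0^\infty\left[\int_0^\pi\frac{\cos(\varphi\nu)g_s}{(\tau^2-\mathsf R(\cos\varphi)^2)_+^{1/2}}\,d\varphi-\int_0^\infty\frac{\sin(\pi\nu)e^{-\xi\nu}g_s}{(\tau^2-\mathsf R(-\cosh\xi)^2)_+^{1/2}}\,d\xi\right]\sqrt s\,ds.$$
Each integrand is taken to be zero where $\tau\le\mathsf R$.

The integrands are tame by Lemma 5.1 and the identity $\sin(\pi\nu)e^{-\xi\nu}=\partial_\xi^2\mathsf E(\xi)\Sigma(\pi)$. They are jointly in $L^{3/2}$, including the Jacobian $e^\xi$ in the second, because
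$$\int_0^1(\tau^2-\mathsf R^2)_+^{-3/4}d\tau\le C|\varrho-s|^{-1/2},\qquad\|e^{-\xi\nu}\|\le e^{-\xi/2}.$$
Apply Lemma 2.3(iii) and differentiate in $\tau$. ∎

*Proof of Proposition 4.3.* Cover $\overline D$ by a locally finite family of balls $B(x_0,r)$, with $1\ge r\ge\tau_0>0$, such that $D$ coincides with a cone $\mathcal C$ with apex $x_0$ in $B(x_0,2r)$. For $0<\tau<\tau_0$, finite speed of propagation gives
$$U(t+\tau)+U(t-\tau)=2\cos(\tau\sqrt{P_{\mathcal C}})\bigl(\mathbf 1_{B(x_0,2r)}U(t)\bigr)\quad\text{in }B(x_0,r).$$
For $t<-L$, the function $U$ is semialgebraic in $(d,x,t)$. By Lemma 5.2, with $(d,t)$ as parameters, we may advance by steps of at least $\tau_0/2$, as in Step 2 above. Hence $U$ is tame on all bounded semialgebraic sets.

Odd reflection and interior estimates give $d_e\nabla^2U\in L^2_{\rm loc}$. For $x$ in a face with normal $n$, put $l=\frac12\min(d_e(x),1)$. Then
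$$l\,\partial_nU(x)=\int_0^l\bigl[\partial_nU-(l-s)\partial_n^2U\bigr](x+sn)\,ds.$$
The integrand is tame and square integrable, so Lemma 2.3(iii) completes the proof. ∎

## 6 A resonance-free region

We prove Proposition 4.4 in two stages. First, the solution is controlled by its size in a thin layer around $\Omega$. Second, (1.1) forces its size in that layer to be small.

Let $k=\lambda-i\mu$ be a point that is not a pole, with $\lambda$ large, $-1\le\mu\le\delta\log\lambda$ and $\delta\le1$. Put $h=1/\lambda$. Let $f\in L^2$ be supported in $B\cap D$, and let $u=\mathcal R(k)f$, extended by zero. Unmarked norms are $L^2$ norms. Write
$$\|v\|_{h,O}=\|v\|_{L^2(O)}+h\|\nabla v\|_{L^2(O)},\qquad X=\|u\|_{h,B},\qquad\rho=h^{999/1000}.$$

By analytic continuation from $\operatorname{Im}k>0$,
$$u=\Phi_k*(f+f_0),\qquad\operatorname{supp}f_0\subset\Omega,\qquad\|f_0\|_{H^{-1}}\le C(\lambda^2X+\|f\|).\tag{6.1}$$
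We use Caccioppoli's inequality without comment. It suffices to prove $X\le\lambda^A\|f\|$ for some $\delta>0$, since such a bound also excludes poles.

**Lemma 6.1.** *There is $C_0$, independent of $\delta$, such that*
$$X\le C\lambda^{C_0\delta}h^{-1/2}X_0,\qquad X_0:=\|u\|_{L^2(\Omega_\rho)}+\|f\|.$$

*Proof.* Write $\lambda^{O(\delta)}$ for a bound $C\lambda^{C_0\delta}$ with $C_0$ depending only on $B$. Let $\chi_h$ be a cutoff at scale $h$ that vanishes near $\Omega$ and equals $1$ in $D\setminus\Omega_{2h}$. Put $v=\chi_hu$. Then
$$v=\Phi_k*(f_1+\chi_hf),\qquad f_1=-[\Delta,\chi_h]u,\qquad\|f_1\|\le Ch^{-2}X_0.$$
The free resolvent estimate [12, Theorem 3.1] gives $\|v\|_{h,3B}\le\lambda^{O(\delta)}h^{-1}X_0$.

Take a smooth partition of unity $1=a_0+\sum_\omega a_\omega$, where $\omega$ runs over the six vectors $\pm e_j$. We require $a_0=0$ for $\frac12\le|\xi|\le2$, and $a_\omega\in C_0^\infty(\{\xi\cdot\omega>\frac14\})$. Choose a real $b_\omega$ in the same class, equal to $1$ near $\operatorname{supp}a_\omega$. We use the same letters for the Fourier multipliers with symbols $a(h\xi)$, $b(h\xi)$.

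Let $\tau=16\delta\log\lambda$. Let $\chi_1$ cut off between the radii $R_1$ and $R_1+1$, with $R_1$ large. Put $v_\omega=e^{-\tau x\cdot\omega}\chi_1v$. It solves an equation with symbol $(\xi-i\tau\omega)^2-k^2$. On the support of $b_\omega(h\xi)$, the imaginary part of this symbol is
$$-2\tau\xi\cdot\omega+2\lambda\mu\le-\lambda.$$
With $f_2=-[\Delta,\chi_1]v$, it follows that
$$\lambda\|b_\omega v_\omega\|^2\le\bigl|\langle e^{-\tau x\cdot\omega}f_1,b_\omega^2v_\omega\rangle\bigr|+\bigl\|b_\omega e^{-\tau x\cdot\omega}(\chi_hf+f_2)\bigr\|\,\|b_\omega v_\omega\|.\tag{6.2}$$

The function $f_2$ is a superposition of waves $e^{ik|x-y|}$ with $y\in B$ and $|x|\approx R_1$. Split it smoothly into parts supported where $x\cdot\omega\ge|x|/8$ and where $x\cdot\omega\le|x|/6$.

* On the first part the weight is at most $\lambda^{-2\delta R_1}$, while the waves grow by at most $\lambda^{\delta(R_1+L+1)}$. For $R_1$ large in terms of $\delta$, this part contributes $O(X_0)$ to the norm in (6.2).
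* On the second part $\omega\cdot\nabla_x|x-y|\le1/5$. Integration by parts in the direction $\omega$ shows that $b_\omega$ maps it to $O(h^\infty)X_0$.

The kernel of $b_\omega^2$ decays rapidly at scale $h$, and $\rho/h$ is a positive power of $\lambda$. Hence $\|b_\omega^2v_\omega\|_{L^2(\Omega_{2h})}\le\lambda^{O(\delta)}X_0$. So (6.2) gives $\|b_\omega v_\omega\|\le\lambda^{O(\delta)}h^{-1/2}X_0$.

Finally let $\chi\in C_0^\infty(3B)$ equal $1$ on $2B$. Since $a_\omega\chi e^{\tau x\cdot\omega}(1-b_\omega)=O(h^\infty)$, the same bound holds for $a_\omega\chi v$. Ellipticity gives
$$\|a_0\chi v\|\le Ch^2\|(\Delta+k^2)\chi v\|\le\lambda^{O(\delta)}X_0.$$
Summing bounds $\|u\|_{L^2(2B)}$, and hence $X$. ∎

The next lemma is a Morawetz-type estimate at a vertex, which we place at the origin. Let $\mathcal C$ be the tangent cone, with cross-section $Y$. Let $-\Delta_YY_j=\Lambda_jY_j$, with the $Y_j$ orthonormal. Here $\Lambda_1>0$, since the complement of $Y$ contains an arc. Write $B_r=B(0,r)$.

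**Lemma 6.2.** *If $v=\sum_j\varrho^{-1}y_j(\varrho)Y_j$ is in the domain of $P_{\mathcal C}$, then for all $r>0$*
$$\frac1r\|v\|_{h,B_r}^2+h^2\sum_j\Lambda_j\int_0^\infty\frac{|y_j|^2}{\varrho^3}\,d\varrho\le C\bigl(\|v\|+h\|(P_{\mathcal C}-\lambda^2)v\|\bigr)^2.$$

*Proof.* By density we may assume that $(P_{\mathcal C}+1)v$ has finitely many modes, with coefficients in $C_0^\infty(0,\infty)$. For one mode put
$$g=-y''+(\Lambda\varrho^{-2}-\lambda^2)y,\qquad e=|y'|^2+(\lambda^2-\Lambda\varrho^{-2})|y|^2.$$
Then $e(0)=e(\infty)=0$, because $\Lambda>0$, and
$$e'=2\Lambda\varrho^{-3}|y|^2-2\operatorname{Re}(g\overline{y'}).$$
So $\sup|e|+\Lambda\int\varrho^{-3}|y|^2\le C\|g\|\|y'\|$. Consequently
$$\int_0^r\bigl(|y'|^2+(\lambda^2+\Lambda\varrho^{-2})|y|^2\bigr)d\varrho\le Cr\|g\|\|y'\|.$$
Sum over the modes and use $\|\nabla v\|^2=\lambda^2\|v\|^2+\langle(P_{\mathcal C}-\lambda^2)v,v\rangle$. ∎

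Put $X_1=X\log\lambda+\|f\|$. Apply the lemma to $u$ times a fixed cutoff. The right-hand side is then at most $CX_1^2$. In particular, about any vertex and for $r\le1$,
$$\|u\|_{h,B_r}\le Cr^{1/2}X_1.\tag{6.3}$$

Now put $r_1=h^{35/36}$. Let $x_0\in\partial\Omega$ and $cr_1\le r\le1$, and suppose that $D$ coincides in $B(x_0,2r)$ with its tangent cone $\mathcal C$ at $x_0$. Define
$$\kappa=\lambda+i/r,\qquad a=r(\lambda r)^{-1/3},$$
$$\Pi=\{x\in\mathcal C\cap B(x_0,2r):\ell_F(x)<2a\text{ for all faces }F\ni x_0\}.$$
The set $\Pi$ lies in the union of the slabs $\{0\le\ell_F<2a\}$, $F\ni x_0$. Let $\chi$ be a cutoff at scale $r$ that equals $1$ on $B(x_0,r)$ and is supported in $B(x_0,2r)$. Put
$$u_1=(P_{\mathcal C}-\kappa^2)(\chi u)=\chi f+\mathcal Lu,\qquad\mathcal L=(k^2-\kappa^2)\chi-[\Delta,\chi].$$

**Lemma 6.3.** *Let $g\in L^2(\mathcal C)$ be supported in $B(x_0,r)$ and within distance $a/2$ of $\Omega$. Let $v=(P_{\mathcal C}-\kappa^2)^{-1}g$. Then*
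$$\Bigl|\int ug\Bigr|\le\int_\Pi|u_1v|+C\bigl(h^2X+\lambda^C\|f\|\bigr)\|g\|.$$

*Proof.* We have $\int ug=\int u_1v$. Choose cutoffs $\theta_F\ge0$ at scale $a$, for $F\ni x_0$, with $\theta_F$ supported in $\{\ell_F\ge a\}$. We require their sum to be at most $1$, and to equal $1$ wherever some $\ell_F\ge2a$. It suffices to bound each $\int\theta_Fu_1v$ by the last term in the statement.

Extend $v$ by zero. Then $v=\Phi_\kappa*(g+g_0)$, where $g_0$ is supported in $\mathbb R^3\setminus\mathcal C\subset\{\ell_F\le0\}$ and $\|g_0\|_{H^{-1}}\le\lambda^C\|g\|$. Insert this and (6.1). The terms containing $f$ are at most $\lambda^C\|f\|\|g\|$. What remains is the pairing of $f_0(y)$ and $(g+g_0)(y')$ with
$$I(y,y')=\int\theta_F(x)\,\bigl[\mathcal L\Phi_k(\cdot-y)\bigr](x)\,\Phi_\kappa(x-y')\,dx.$$
By (1.1), we need only consider $y\in B$ and $\ell_F(y),\ell_F(y')\le3a/4$.

We claim that $I$ and its derivatives of any fixed order are $O(h^\infty)e^{-|y'-x_0|/2r}$, which proves the lemma. If $|y'-x_0|\ge r(\lambda r)^{1/6}$, this follows from the decay of $\Phi_\kappa$, because $\lambda r\ge c\lambda^{1/36}$.

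Otherwise consider the phase $\varphi=|x-y|+|x-y'|$, and let $\partial$ be the derivative in the direction $n_F$. Then
$$\partial\varphi\ge\frac a4\Bigl(\frac1{|x-y|}+\frac1{|x-y'|}\Bigr)\ge\frac{ca}{r(\lambda r)^{1/6}},\qquad|\partial^{j+1}\varphi|\le C_ja^{-j}\partial\varphi.$$
Each derivative of the amplitude multiplying $e^{i\lambda\varphi}$ costs at most $C/a$. So each integration by parts gains a factor
$$C(\lambda a\,\partial\varphi)^{-1}\le C(\lambda r)^{-1/6}.$$
This proves the claim. ∎

**Lemma 6.4.** *In Lemma 6.3, suppose that $x_0$ is not a vertex and that $g$ is supported in $\Omega_\rho$. Then*
$$\|v\|_{L^2(\Pi)}\le C(\lambda\rho)^2h^{3/2}a^{1/2}\log\lambda\;\|g\|.$$

*Proof.* Note that $\rho\le a/2$. The cone $\mathcal C$ is a wedge of angle $\beta\in[\pi,2\pi]$, or two half-spaces, which we treat separately. Take the Fourier transform along the edge, with dual variable $\zeta$, and put $p=(\zeta^2-\kappa^2)^{1/2}$, $\operatorname{Re}p>0$. For $|\zeta|\ge4\lambda$ the planar resolvent has norm at most $h^2$, which suffices. So assume $|p|\le6\lambda$, and let $G$ be the kernel (5.2). We use, for $\operatorname{Re}z\ge0$,
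$$|K_0(z)|\le C|z|^{-1/2},\qquad|K_1(z)|\le C(|z|^{-1}+|z|^{-1/2}).$$

*Step 1: the diffracted part.* Let $\mathsf M_d(\varphi)$ be the integral term of $\mathsf M[g]$ in (5.2). We show that, for $\varphi\not\equiv\pm\pi\pmod{2\beta}$,
$$|\mathsf M_d'(\varphi)|\le C\frac{\sqrt{\varrho s}}{\varrho+s}.\tag{6.4}$$
The Cauchy–Riemann equations give $\partial_\varphi\mathsf J=\partial_\xi\mathsf Q$, where
$$\mathsf Q=\beta^{-1}\sum_\pm\pm\operatorname{Re}Z(\pi\pm\varphi+i\xi).$$
Also $\mathsf Q=0$ at $\xi=0$, because $\operatorname{Re}Z=-\frac12$ on the real axis. Integrate by parts, and put $t=\mathsf R(-\cosh\xi)$ and $t_0=\varrho+s$. This gives
$$\mathsf M_d'=\frac1{2\pi}\int_{t_0}^\infty pK_1(pt)\,\mathsf Q\,dt.$$
By the series for $Z$, both $|\mathsf Q|$ and its variation on $[t,\infty)$ are at most
$$\frac C{\sinh(\xi/2)}=2C\sqrt{\varrho s}\,(t^2-t_0^2)^{-1/2}.$$
On $(t_0,t_0+1/|p|)$, take absolute values. On the rest of the range, integrate by parts using the bound for $K_0$. Each part is at most $C\sqrt{\varrho s}/t_0$, which proves (6.4).

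*Step 2: comparison with a half-plane.* By symmetry assume that the source point $(s,\theta')$ has $\theta'\le\beta/2$. Then $s\theta'\le\pi\rho$, and so $\theta'\le C\rho/(s+\rho)$. Let $G_0$ be the Dirichlet Green's function of the half-plane $0<\theta<\pi$, extended by zero. Put $\gamma(\varphi)=K_0(p\mathsf R(\cos\varphi))/2\pi$.

For $\varrho\ne s$, the function $\mathsf M[g]$ is smooth, since its Fourier series converges geometrically. So $G=-\int_{\theta-\theta'}^{\theta+\theta'}\mathsf M[g]'\,d\varphi$. If $\theta+\theta'\le\pi$, the terms other than $\mathsf M_d'$ give exactly $G_0$. Otherwise those terms, and $G_0$ itself, involve $\gamma'$ only within $2\theta'$ of $\pm\pi$. Hence
$$|G-G_0|\le C\theta'\frac{\sqrt{\varrho s}}{\varrho+s}+C\int_{\pi-2\theta'}^\pi|\gamma'|\,d\varphi.$$

If $\varrho+s\ge100\rho$, then on this range $\mathsf R\ge c(\varrho+s)$ and $|\partial_\varphi\mathsf R|\le Cs\theta'\le C\rho$. Therefore
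$$|G-G_0|\le C\rho\,(\lambda\rho)^{1/2}(s+\rho)^{-1/2}(\varrho+\rho)^{-1/2}.$$
If $\varrho+s<100\rho$, we take $\mathsf R$ as the variable of integration and obtain
$$|G-G_0|\le C(\lambda\rho)^{1/2}+C\log\frac{\varrho+s}{|\varrho-s|}.$$
So the Hilbert–Schmidt norm of $G-G_0$, from the cross-section of the layer to that of $\Pi$, is at most $C(\lambda\rho)^{1/2}\rho^{3/2}a^{1/2}\log\lambda$.

*Step 3: the half-plane.* Let $t,t'$ be the heights of the two points above the boundary. After a tangential Fourier transform with dual variable $\zeta'$, the kernel $G_0$ becomes
$$\frac12\int_{|t-t'|}^{t+t'}e^{-\sigma(\zeta'^2+p^2)^{1/2}}d\sigma,$$
which has modulus at most $t'$. Since $t<2a$ and $t'\le\pi\rho$, the norm of $G_0$ is at most $C\rho^{3/2}a^{1/2}$. Plancherel's theorem in $\zeta$ completes the proof. ∎

*Proof of Proposition 4.4.* We shall show that
$$\|u\|_{L^2(\Omega_\rho)}\le Ch^{1/2+1/500}X+C\lambda^C\|f\|.\tag{6.5}$$
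Given this, take $\delta=\min(1,1/(1000C_0))$ in Lemma 6.1. The term containing $X$ can then be absorbed for large $\lambda$, and the proposition follows.

*Vertices.* Let $x_0=0$ be a vertex, and take $r$ fixed, so that $a$ is of order $h^{1/3}$. Call a mode *low* if $\Lambda_j\le m^2$, where $m=h^{-1/18}$. By Lemma 6.2, the norm on $B_{r_1}$ of the remaining modes of $u$ is at most
$$Cr_1^{3/2}m^{-1}\lambda X_1=Ch^{37/72}X_1.$$

Let $g$ be the complex conjugate of the low part of $u$, restricted to $B_{r_1}$. Then $\int ug=\|g\|^2$, and $v$ has only low modes. Lemma 6.2 bounds the resolvents at $\kappa$ and $\bar\kappa$, from $L^2$ to $L^2(B_{r_1})$, by $Chr_1^{1/2}$. By duality, $\|v\|\le Chr_1^{1/2}\|g\|$.

From (5.4) with $\sigma=1/m$ we get $\sum_{\rm low}|Y_j|^2\le Cm^2$ pointwise. On a sphere of radius at least $\sqrt a$, the set $\Pi$ has angular measure $O(\sqrt a)$. Hence
$$\|v\|_{L^2(\Pi\setminus B_{\sqrt a})}\le Cma^{1/4}\|v\|.$$
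Also $\|u_1\|\le C\lambda X_1$. By (6.3),
$$\|u_1\|_{L^2(B_{\sqrt a})}\le C\lambda a^{1/4}X_1\log\lambda.$$
Therefore
$$\int_\Pi|u_1v|\le C\lambda X_1\,ma^{1/4}\,hr_1^{1/2}\|g\|\le Ch^{37/72}X_1\|g\|.$$
By Lemma 6.3, $\|u\|_{L^2(B_{r_1})}$ obeys the bound in (6.5).

*Edges and faces.* Near a vertex the geometry is scale invariant. By compactness on dyadic shells, we can cover the rest of $\Omega_\rho$ by $O(\log\lambda)$ balls $B(x_0,r)$ of the kind considered above. For each of them $x_0$ is not a vertex, and $r$ is comparable to $d_v(x_0)$.

By (6.3), $\|u_1\|\le C\lambda r^{-1/2}X_1\log\lambda$. Take $g=\bar u$ on $\Omega_\rho\cap B(x_0,r)$, and zero elsewhere. Lemmas 6.3 and 6.4 give
$$\|g\|\le Ch^{1/2}(\lambda\rho)^2(\lambda r)^{-1/6}X_1\log^2\lambda+Ch^2X+C\lambda^C\|f\|.$$
Here $(\lambda\rho)^2(\lambda r)^{-1/6}\le Ch^{1/216-1/500}$, and $\frac1{216}-\frac1{500}>\frac1{500}$. Summing over the balls proves (6.5). ∎

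## 7 $hp$ approximation space and best approximation results

Fix $M$, and take the cells and phases of Theorem 4.1. For integers $n\ge2$ and $p\ge1$, consider the mesh on $[0,1]$ with interior nodes $2^{-i}$ and $1-2^{-i}$, $1\le i\le n$. Let $\mathcal P_{p,n}$ be the space of piecewise polynomials of degree at most $p$ on this mesh that vanish on the two end elements.

Call a direction $d'$ *admissible* if, for each chart of $\Gamma$, it lies in a base cell and both of its reference coordinates are in $[2^{-n},1-2^{-n}]$. The other directions form a set of measure $O(2^{-n})$. So for any $d$ we can choose an admissible $d'$ with $|d-d'|\le C2^{-n/2}$.

The nonempty slices $E(d')=\{x:(d',x)\in E\}$ partition $\Gamma$ up to a null set. Each is a planar cell, whose reference coordinates we denote by $(s_1,s_2)\in(0,1)^2$. Define
$$V_{N,k}=\operatorname{span}\Bigl\{\mathbf 1_{E(d')}(x)\,e^{ik\psi_{E,j}(d',x)}P_1(s_1)P_2(s_2):\ \text{all }E,j,\quad P_1,P_2\in\mathcal P_{p,n}\Bigr\}.\tag{7.1}$$
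Its dimension satisfies $N\le Cn^2p^2$.

**Theorem 7.1.** *There are $A,b,C>0$, depending only on $\Omega$ and $M$, such that for all $k\ge2$ and $d\in\mathbb S^2$*
$$\inf_{v\in V_{N,k}}\|\phi-v\|_{\mathcal H}\le Ck^{-M}+Ck^A\bigl(e^{-bn}+e^{An-bp}\bigr).$$

*Proof.* It suffices to estimate the error in $L^{q_0}(\Gamma)$. By (4.4), replacing $d$ by $d'$ costs at most $Ck^A2^{-n/2}$.

Let $\Gamma_0$ be the set on which $s_1$ or $s_2$ lies in an end element. All members of $V_{N,k}$ vanish on $\Gamma_0$, and its area is $O(2^{-n})$. By Hölder's inequality and (4.4),
$$\|\phi\|_{L^{q_0}(\Gamma_0)}\le Ck^A2^{-n(1/q_0-1/q)}.$$

Each inner element has length comparable to its distance from $\{0,1\}$. Hence the map $s\mapsto\log(s/(1-s))$ sends a Bernstein ellipse about that element into the strip of Theorem 4.1, with a parameter greater than $1$ that is the same for all elements. Its image has modulus $O(n)$. The two coordinates $w_i$ belonging to $d'$ are also $O(n)$, by admissibility.

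So on each product of inner elements, every amplitude is holomorphic in a product of such ellipses and is bounded there by $Ck^7e^{An}$. Its truncated tensor-product Chebyshev series has uniform error at most $Ck^7e^{An-bp}$. Substituting these polynomials in (4.1) proves the theorem. ∎

**Remark 7.2.** The cells and phases do not require knowledge of the solution. In Lemma 2.3 they are produced from the semialgebraic data in Definition 2.1, and do not depend on the holomorphic functions $G$. In §5 those data are generated from the geometry in finitely many steps, with generic choices of the time increments. The construction makes no attempt to minimise the number of phases, which may grow quickly with $M$.

## 8 Galerkin method

The Galerkin solution $\phi_N\in V_{N,k}$ is defined by
$$\langle A_k\phi_N,v\rangle=\langle f_k,v\rangle\qquad\text{for all }v\in V_{N,k}.$$
Replacing $\phi$ by $\phi_N$ in (3.1) defines $u_N$. The same replacement in the far field pattern
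$$u^\infty(\hat x)=-\frac1{4\pi}\int_\Gamma e^{-ik\hat x\cdot y}\phi(y)\,ds(y)$$
defines $u_N^\infty$.

*Proof of Theorem 1.2.* Use Theorem 7.1 with $M+4$ in place of $M$. Take $n=\lceil c_1\log k\rceil$ and $p=\lceil c_2\log k\rceil$, choosing first $c_1$ and then $c_2$ large enough. Then $N\le C\log^4k$, and the best approximation error is at most $Ck^{-M-4}$. By Lemma 3.1,
$$\|\phi-\phi_N\|_{\mathcal H}\le Ck^{-M-2}.$$
If $\operatorname{dist}(x,\Omega)\ge1/k$, the functions $\Phi_k(x-\cdot)$ and $e^{-ik\hat x\cdot(\cdot)}$ have norm at most $Ck^2$ in the dual of $\mathcal H$. Hence $|u(x)-u_N(x)|$ and $\|u^\infty-u_N^\infty\|_{L^\infty(\mathbb S^2)}$ are at most $Ck^{-M}$. ∎

**Remark 8.1.** By Babinet's principle, as in [17, §3], the density for the screen $\Gamma$ also solves the problem of transmission through the aperture $\Gamma$ in a sound-hard plane. Theorem 1.2 therefore covers polygonal apertures as well.
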